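\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\sq}{\mathsf q}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}

\title{One directed landscape for all directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

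\begin{document}
\maketitle

\begin{abstract}
Brownian last passage percolation converges to the directed landscape in a narrow window around a fixed direction. We show that a single directed landscape approximates the whole model, in all directions, at all locations and on all scales. After an explicit change of coordinates, the error within $n$ lines of the origin is of order at most $n^{1/4}\log^6 n$. We also show that no coupling and no deterministic change of coordinates can improve the exponent $1/4$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $B_k$, $k\in\Z$, be independent two-sided standard Brownian motions. For points $p=(x,k)$ and $q=(y,l)$ in $\R\times\Z$ with $x<y$ and $k<l$, the Brownian last passage value is
$$
B[p\to q]=\max_{x=\pi_k\le\dots\le\pi_l=y}\ \sum_{i=k+1}^l B_i(\pi_i)-B_i(\pi_{i-1}).
$$
Define the \textbf{direction} of the pair and the centred value by
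$$
\rho=\rho(p,q)=\sqrt{\frac{y-x}{l-k}},\qquad \bar B[p\to q]=B[p\to q]-2\sqrt{(y-x)(l-k)}.
$$
The centred value is of order $\rho\,(l-k)^{1/3}$. \citet{DOV} constructed its scaling limit, the directed landscape $\cL$, a random continuous function on $\R^4_\uparrow=\{(x,s;y,t):s<t\}$. Let $\cR(x,s;y,t)=\cL(x,s;y,t)+(x-y)^2/(t-s)$ be the stationary version of $\cL$. Their Theorem 1.5 shows that
\begin{equation}\label{E:DOV}
n^{-1/3}\bar B\big[(ns+2xn^{2/3},\lfloor ns\rfloor)\to(nt+2yn^{2/3},\lfloor nt\rfloor)\big]\ \longrightarrow\ \cR(x,s;y,t)
\end{equation}
in law, uniformly on compact sets.

The limit \eqref{E:DOV} sees a small part of the model: pairs at distance of order $n$ that lie within $O(n^{2/3})$ of one line. Every other line, and every other length scale, gives its own copy of the landscape. Our main theorem finds all of these copies inside one. Define
$$
\phi_\rho(x,k)=\Big(\frac{x-3k\rho^2}{2},\ k\rho^3\Big),
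$$
and, with $\rho=\rho(p,q)$, define the error
$$
\cE(p,q)=\bar B[p\to q]-\cR\big(\phi_\rho(p);\phi_\rho(q)\big).
$$

\begin{theorem}[One landscape for all directions]\label{T:main}
There is a coupling of $B$ with a directed landscape, and a constant $C$, with the following property. For all $x<y$ and $k<l$, with $N=|k|+|l|$,
\begin{equation}\label{E:tail}
\p\big(|\cE(p,q)|>C\rho\, r^3N^{1/4}\big)\le e^{-r}\qquad\text{for all } r\ge C\log^2(N+1).
\end{equation}
Moreover, there is an almost surely finite random variable $\mathsf C$ such that
\begin{equation}\label{E:uniform}
|\cE(p,q)|\le \mathsf C\rho\, N^{1/4}\log^6(2+N+|x|+|y|)
\end{equation}
simultaneously for all $k<l$ and all $x,y\in\R$ with $y-x\ge1$.
\end{theorem}

The exponent $1/4$ is the best possible, even if the coupling and the coordinates may depend on $n$, and only values between two fixed lines are approximated.

\begin{theorem}[Optimality]\label{T:lower}
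Let $I,I'$ be compact intervals of positive length with $\max I<\min I'$. There is $c>0$ such that the following holds for all large $n$. For every coupling of $B$ and $\cL$, and all deterministic functions $\Phi:nI\times nI'\to\R^4_\uparrow$ and $\mu:nI\times nI'\to\R$, some $(x,y)\in nI\times nI'$ satisfies
$$
\p\Big(\big|B[(x,0)\to(y,n)]-\cL(\Phi(x,y))-\mu(x,y)\big|\ge cn^{1/4}\Big)\ge c.
$$
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item Theorem \ref{T:main} has no scaling parameter and no compact set. In the box $[-n,n]^2$, with directions in a compact subset of $(0,\infty)$, it gives a uniform error $O(n^{1/4}\log^6n)$ for a field that fluctuates on the scale $n^{1/3}$.
\item Theorem \ref{T:main} contains a quantitative form of \eqref{E:DOV}. There $\rho=1+O(n^{-1/3})$. The shear $(x,t)\mapsto(x+t,t)$ preserves the law of $\cR$ and takes $\phi_\rho(x,k)$ to
$$
\Big(\frac{x-k}2+k(\rho-1)^2(\rho+\tfrac12),\ k\rho^3\Big)=\Big(\frac{x-k}2+O(n^{1/3}),\ k+O(n^{2/3})\Big).
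$$
By the modulus of continuity \ref{F:modulus} below, the two sides of \eqref{E:DOV} can therefore be coupled within $O(n^{-1/12}\log^6n)$ on compact sets. We use \eqref{E:DOV} in the proof of Theorem \ref{T:main} to identify a limit.
\item No regularity of $\Phi$ or $\mu$ is assumed in Theorem \ref{T:lower}. The obstruction is geometric and needs a macroscopic range of directions. The theorem does not determine the best rate in the single window of \eqref{E:DOV}; see Section \ref{S:open}.
\end{enumerate}
\end{remark}

The coupling comes from sorting. The Pitman transform exchanges two adjacent Brownian lines of different drifts without changing last passage values across them. Iterating it places a line on each edge of a lattice that has one axis for every drift. One axis carries $B$, and an axis of very negative drift carries an approximation of $\cL$. A stationary profile of slope $\la$ gains $1/\la$ per line of $B$, while its growth rate in the landscape is quadratic in $\la$. The map $\phi_\rho$ is read off from the expansion $1/\la\approx3\rho-3\rho^2\la+\rho^3\la^2$ at $\la=1/\rho$.

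The difficulty is to compare points on different axes, since no path joins them. Our deterministic input, Proposition \ref{P:barrier}, says that last passage to a point in one family of lines equals last passage to the left of a barrier in the other. It has two consequences. First, the difference of stationary profiles at the two points cannot rise, fall and rise again as a function of the slope. A doubling argument turns this shape constraint into the bound $n^{1/4}$. Second, the barrier has a symmetry between the start and end points, which lets us transport a short pair over a distance much greater than its length.

For Theorem \ref{T:lower}, suppose that the error is $H$. Two long geodesics that arrive at one point at an angle less than $1/H$ share their last $H^3$ lines. So their images must end within time about $H^3$ of each other. Turning through an angle of order one then moves the end time by at most $H^4$. If $H^4\ll n$, durations in the landscape become additive functions of the two endpoints. This is incompatible with the duration $(y-x)^{3/2}n^{-1/2}$ forced by the one-point law.

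\medskip

Convergence to the directed landscape is now known for other solvable last passage models \citep{DV21}, the KPZ equation \citep{Wu}, and coloured exclusion processes \citep{ACH}. \citet{DZ} give a general convergence criterion, and \citet{DS} give a new proof for Brownian last passage percolation. These are limit theorems around a fixed direction. We know of no earlier approximation across macroscopic directions, or lower bound like Theorem \ref{T:lower}.

The closest work is that of \citet{DV24}. They use Pitman transforms to couple Brownian environments of all drifts with the landscape on a half-plane, and prove that \eqref{E:DOV} then holds in probability. Our coupling is built on their idea, and our barrier plays the role of the boundary of their truss of disjoint paths. The algebra of Pitman transforms is due to \citet{BBO}. For its use in describing stationary profiles jointly, see \citet{FS} and \citet{BEMSS}. We also use the exit point argument of \citet{EJS} and the comparison method of \citet{CP}. Section \ref{S:lower} resamples a time strip, as in \citet{DSV}, and uses a space-time version of the local additivity of the Airy sheet found by \citet{Pim}.

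\subsection{Outline of the paper}

Section \ref{S:prelim} collects known facts and builds the lattice of lines. Section \ref{S:barrier} is deterministic and constructs barriers. Section \ref{S:profiles} estimates stationary profiles, and Section \ref{S:coupling} proves Theorem \ref{T:main}. Section \ref{S:lower} proves Theorem \ref{T:lower} and depends only on Section \ref{S:prelim}. Constants $c,C>0$ may change from line to line.

\section{Preliminaries}\label{S:prelim}

\subsection{The directed landscape}

We call $(x,s;y,t)\in\R^4_\uparrow$ a \textbf{segment} of \textbf{duration} $t-s$, and identify it with a straight segment in the plane. The following facts are from \citet{DOV}, with their numbering.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F:basic} (Lemma 9.1, Definition 10.1, Lemma 10.2.) The landscape has independent increments on disjoint time intervals, and $\cL(x,r;y,t)=\max_z\cL(x,r;z,s)+\cL(z,s;y,t)$. It is a scaled parabolic Airy process in each spatial variable. For $y<y'$, the difference $\cL(x,s;y',t)-\cL(x,s;y,t)$ is nondecreasing in $x$. The law of $\cR$ is invariant under translations, shears $(x,t)\mapsto(x+ct,t)$, the flip $(p;q)\mapsto(-q;-p)$, and scaling of values, space and time by $\sigma,\sigma^2,\sigma^3$.
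\item\label{F:tails} (Theorems 2.3 and 2.5.) The variable $(t-s)^{-1/3}\cR(x,s;y,t)$ has the GUE Tracy--Widom law. Both it and $\rho^{-1}(l-k)^{-1/3}\bar B[p\to q]$ exceed $m$ in absolute value with probability at most $Ce^{-cm^{3/2}}$.
\item\label{F:two} (Lemma 10.4.) Suppose that the start times, and the end times, of segments $u,v$ differ by at most $d$, and that the endpoints of $u$ are within horizontal distance $d'$ of the line through $v$. Then $|\cR(u)-\cR(v)|>m(d^{1/3}+d'^{1/2})$ with probability at most $Ce^{-cm^{3/2}}$.
\item\label{F:modulus} (Proposition 10.5.) Let $b\ge2$ and $\ep\le1$. For all segments $u,v\in[-b,b]^4$ of duration at least $\ep$ with $|u-v|\le(\ep/b)^3$, we have $|\cR(u)-\cR(v)|\le\mathsf C|u-v|^{1/4}$, where $\p(\mathsf C>m)\le Cb^{10}\ep^{-6}e^{-cm^{3/2}}$.
\item\label{F:argmax} (Lemma 9.5.) Fix a segment and a time at distance $d$ from the nearer of its two ends. The geodesic between its endpoints is farther than $md^{2/3}$ from the segment at that time with probability at most $Ce^{-cm^3}$.
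\item\label{F:geod} (Theorems 1.7 and 1.8.) The geodesic between two fixed points is almost surely unique and continuous. Last passage paths converge uniformly to it, jointly with \eqref{E:DOV}.
\end{enumerate}

\subsection{Sorting lines}

A \textbf{line of drift} $c$ is a continuous function $f:\R\to\R$ with $f(x)/x\to c$ as $x\to\pm\infty$. A \textbf{stack} is a sequence of lines $(f_1,\dots,f_m)$, listed from the bottom. A \textbf{path} across it is a vector $\pi_0\le\dots\le\pi_m$, with length $|\pi|=\sum_i f_i(\pi_i)-f_i(\pi_{i-1})$. The last passage value from $x$ to $y$ is the largest length of a path with $\pi_0=x$ and $\pi_m=y$; it is $-\infty$ if $x>y$. Length is a sum of functions of single coordinates. So exchanging coordinates between two paths preserves their total length, and in particular
\begin{equation}\label{E:lattice}
|\pi\wedge\pi'|+|\pi\vee\pi'|=|\pi|+|\pi'|.
\end{equation}

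If $f$ has larger drift than $g$, define the \textbf{queue} and the \textbf{swap} by
$$
\sq(x)=\max_{z\le x}\,(f-g)(z)-(f-g)(x),\qquad (f,g)\mapsto(g-\sq,\,f+\sq).
$$
The swap exchanges the two drifts. The \textbf{rotation} of a stack is obtained by reversing its order and replacing each line $f$ by $-f(-\,\cdot)$.

\begin{lemma}\label{L:swap}\leavevmode
\begin{enumerate}[label=(\roman*),nosep]
\item Swapping adjacent lines preserves last passage values across a stack.
\item The two ways of reversing three lines of decreasing drifts by swaps give the same stack.
\item Rotating the output of a swap and swapping again gives the rotation of the input.
\item If $f,g$ are independent Brownian motions of drifts $c>d$, then, up to constants, the outputs are independent Brownian motions of drifts $d,c$. Each $\sq(x)$ is exponential of rate $c-d$ and is independent of the increments of the outputs on $(-\infty,x]$.
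\end{enumerate}
\end{lemma}

\begin{proof}
The queue has arbitrarily negative zeros, and to the right of a zero the swap is the two-line melon map. So (i) is Lemma 4.2 of \citet{DOV}.

For (ii), start with $(f,g,h)$. By (i), both routes give the top line $\max_z f(z)+G(z,\cdot)$, where $G$ is last passage across $(g,h)$. The map $(f,g,h)\mapsto(-h,-g,-f)$ commutes with swaps, so the bottom lines also agree. The sum of the lines is preserved, so the middle lines agree.

For (iii), let $M$ be the running maximum of $f-g$. The upper output minus the lower output is $V=2M-(f-g)$. Since $f-g\to\infty$, we have $\min_{z\ge x}V(z)=M(x)$. Hence $\sq(x)=V(x)-\min_{z\ge x}V(z)$, which is the queue of the rotated output at $-x$.

Part (iv) is the Brownian Burke theorem of \citet{HW}; see also \citet{OY}.
\end{proof}

Let $\cD\subset\R$ be a finite set of drifts, and let $e_c$, $c\in\cD$, be the basis of $\Z^\cD$. In a finite box of $\Z^\cD$, an increasing lattice path from the least to the greatest corner is a word in the letters $\cD$. Put independent Brownian motions, with the indicated drifts, along the word whose letters are in decreasing order. Every other word is reached from this one by swaps. Two sequences of swaps leading to the same word are reduced expressions of one permutation, so they are related by commutations and braid moves. By Lemma \ref{L:swap}(ii), each word receives a well-defined stack.

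Two words through the same edge are connected by swaps and inverse swaps that avoid this edge. So each edge $(S,S+e_c)$ receives a well-defined line of drift $c$. Since swaps preserve sums, this line is $\tau(\cdot,S+e_c)-\tau(\cdot,S)$ for a function $\tau$.

By Lemma \ref{L:swap}(iv), the lines along any increasing lattice path are independent Brownian motions, up to additive constants. So the laws for different boxes are consistent, and define the \textbf{array} on $\Z^\cD$, with lines taken modulo constants. Its \textbf{points} are the elements $P=(x,S)$ of $\R\times\Z^\cD$. For $z\in\R$ we write $P+z=(x+z,S)$. The law of the array is invariant under translations and, by Lemma \ref{L:swap}(iii), under the rotation $P\mapsto-P$. Restricting to a subset of the axes gives the array for that subset, so we may add drifts to $\cD$ when needed. Whenever we use $\tau$, we work in a sufficiently large box.

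For $P=(x,S)$ and $Q=(y,S')$ with $S\le S'$ and $S\ne S'$, let $G(P,Q)$ be the last passage value from $x$ to $y$ across the stack on any increasing lattice path from $S$ to $S'$. Write $\nabla_uF(P)=F(P+u)-F(P)$.

\begin{lemma}\label{L:mixed}
Let $m,m'\ge1$ and $c\ne d$. Then $\nabla_{me_c}\nabla_{m'e_d}\tau(P)$ is a sum of $mm'$ independent exponential variables of rate $|c-d|$. For $z\in\R$, the variable $\nabla_z\nabla_{me_c}\tau(P)$ is normal with mean $mcz$ and variance $m|z|$.
\end{lemma}

\begin{proof}
The first quantity is the sum of the queues at $x$ over the squares of a rectangle. Perform these swaps one at a time. By Lemma \ref{L:swap}(iv) and induction, the queues found so far are independent of each other and of the increments of the current stack on $(-\infty,x]$. Those increments determine the remaining queues. The second quantity is a sum of increments of $m$ independent lines.
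\end{proof}

We will use that a normal or gamma variable $X$ satisfies
\begin{equation}\label{E:crude}
\p\big(|X-\E X|>4r\sqrt{\operatorname{Var}X}\big)\le2e^{-r},\qquad r\ge1.
\end{equation}

\subsection{Stationary profiles}

Let $\la$ be larger than the drifts of the lines that our paths cross. Add $\la$ to $\cD$ and define the \textbf{stationary profile}
$$
h^\la(P)=\tau(P)-\tau(P-e_\la).
$$
The function $z\mapsto h^\la(P+z)-h^\la(P)$ is a Brownian motion of drift $\la$, independent of the lines above $P$. The definition of the swap gives
\begin{equation}\label{E:evolution}
h^\la(Q)=\max_{z\in\R}h^\la(O+z)+G(O+z,Q).
\end{equation}
For $\la<\mu$, the function $z\mapsto(h^\mu-h^\la)(P+z)$ is a running maximum, so it is nondecreasing. By Lemma \ref{L:mixed}, for a displacement $u=(x,S)$ we have
$$
\E\,\nabla_uh^\la(P)=m_u(\la):=\la x+\sum_c\frac{S_c}{\la-c}.
$$

A path attaining the maximum in \eqref{E:evolution} is a \textbf{$\la$-geodesic} to $Q$. It passes to the right of $O$ if it starts at $O+z$ with $z\ge0$, and to the left if $z\le0$. Let $Q'=Q+s$ with $s\ge0$. The following are immediate from \eqref{E:lattice} and the monotonicity of $h^\mu-h^\la$.
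\begin{enumerate}[label=(G\arabic*)]
\item\label{G:order} For $\la\le\mu$, the minimum of a $\la$-geodesic to $Q$ and a $\mu$-geodesic to $Q'$ is a $\la$-geodesic to $Q$. Their maximum is a $\mu$-geodesic to $Q'$.
\item\label{G:compare} If a $\la$-geodesic to $Q$ passes to the right of $O$, then
$$
G(O,Q')-G(O,Q)\le h^\la(Q')-h^\la(Q).
$$
If a $\la$-geodesic to $Q'$ passes to the left of $O$ and $G(O,Q)>-\infty$, the reverse inequality holds.
\end{enumerate}

The next lemma is the Brownian case of the argument of \citet{EJS}, which rests on an identity of \citet{Rains}.

\begin{lemma}\label{L:exit}
Let $Q-O=v=(x,S)$, where $x\ge0$, $S\ge0$ and $S\ne0$. Let $\theta>0$, with $\la-2\theta$ larger than all drifts used by $S$. Then
\begin{align*}
\p(\text{some $\la$-geodesic to $Q$ passes to the right of }O)&\le\exp\Big(\frac{\theta^2}2\max_{[\la,\la+2\theta]}m_v'\Big),\\
\p(\text{some $\la$-geodesic to $Q$ passes to the left of }O)&\le\exp\Big(-\frac{\theta^2}2\min_{[\la-2\theta,\la]}m_v'\Big).
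\end{align*}
\end{lemma}

\begin{proof}
Write $h^\la(O+z)-h^\la(O)=X(z)+\la z$. Let $F_+(\nu)$ and $F_-(\nu)$ be the maxima of $X(z)+\nu z+G(O+z,Q)$ over $z\ge0$ and $z\le0$. Set $F(\mu,\nu)=F_-(\mu)\vee F_+(\nu)$. Changing the drift on $[0,x]$ from $\nu$ to $\mu$ by the Cameron--Martin formula, and using Lemma \ref{L:mixed}, gives
$$
\E e^{(\mu-\nu)F(\mu,\nu)}=e^{(\mu^2-\nu^2)x/2}\,\E e^{(\mu-\nu)(h^\mu(Q)-h^\mu(O+x))}=\exp\int_\nu^\mu m_v.
$$
The function $F_+$ is nondecreasing and $F_-$ is nonincreasing. So on the first event, $F(\la+2\theta,\la+\theta)=F(\la,\la+\theta)$. By Cauchy--Schwarz, the square of its probability is at most
$$
\E e^{\theta F(\la+2\theta,\la+\theta)}\;\E e^{-\theta F(\la,\la+\theta)}=\exp\Big(\int_{\la+\theta}^{\la+2\theta}m_v-\int_\la^{\la+\theta}m_v\Big).
$$
This gives the first bound. On the second event $F(\la-\theta,\la-2\theta)=F(\la-\theta,\la)$, and we argue in the same way.
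\end{proof}

\section{Barriers}\label{S:barrier}

Fix two drifts $b>a$, and write points as $(x,k,j)$, where $k$ counts lines of drift $b$ and $j$ counts lines of drift $a$. The points $(\cdot,0,i)$ form \textbf{level} $i$. Let $A_i$ be the line between levels $i-1$ and $i$.

\begin{definition}
Let $Q=(y,k,0)$ and $J\ge1$. A \textbf{barrier} for $Q$ of height $J$ consists of numbers $y=\ga_0\le\dots\le\ga_J\le\infty$ and upper semicontinuous functions $W_0,\dots,W_J:\R\to[-\infty,\infty)$ with one-sided limits, such that $W_0(z)=G((z,0,0),Q)$ and
\begin{equation}\label{E:barrier}
W_i(z)=\max_{z\le z'\le\ga_i}A_{i+1}(z')-A_{i+1}(z)+W_{i+1}(z'),\qquad 0\le i<J.
\end{equation}
An empty maximum is $-\infty$. A path across the lines $A_i$ is \textbf{admissible} if $\pi_{i+1}\le\ga_i$ for each of its steps. A point $O=(x,0,j)$ is \textbf{outside} the barrier if $x<\ga_j$. In this case $W(O)$ denotes the interval $[W_j(x+),W_j(x)]$.
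\end{definition}

Thus $W_j(x)$ is the maximum of $|\pi|+W_J(\pi_J)$ over admissible paths from $O$ to level $J$. We think of it as a last passage value from $O$ to $Q$, although for $j>0$ no increasing lattice path joins them.

Rotation exchanges the roles of $O$ and $Q$. Indeed, measured from the lattice point $-(k,j)$, the point $-O$ has lattice coordinates $(k,0)$, and $-Q$ has lattice coordinates $(0,j)$. The next proposition says that barriers exist, and that the value from $O$ to $Q$ can be computed from either end.

\begin{prop}\label{P:barrier}
Let $Q=(y,k,0)$ and $O=(x,0,j)$, where $k\ge2$ and $0\le j<J$. There is a barrier $(\ga,W)$ for $Q$, and a barrier $(\ga^*,W^*)$ for $-O$ in the rotated array, both of height $J$, with the following property. If $O$ is outside the first and $-Q$ is outside the second, then the intervals $W(O)$ and $W^*(-Q)$ intersect.
\end{prop}

We pass to positive temperature, where a line can be removed from a stack by differentiating. The barrier will be the first zero of the resulting function.

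\begin{proof}
\textbf{Step 1: Positive temperature.} For $\beta>0$ and a smooth line $f$, let $K_f(x,y)=e^{\beta(f(y)-f(x))}$. Extend this to stacks by the associative rule
$$
K_{(f,g)}(x,y)=\int_x^yK_f(x,z)K_g(z,y)\,dz,
$$
where the integral is oriented, so that $K$ is defined for all $x,y\in\R$. If $f$ has larger drift than $g$, put $I(x)=\int_{-\infty}^xe^{\beta(f-g)}$. Following \citet{OY}, define the $\beta$-swap
$$
(f,g)\mapsto\big(f-\beta^{-1}\log I,\ g+\beta^{-1}\log I\big).
$$
It exchanges the drifts. It also preserves $K$, since both stacks have kernel $e^{\beta(g(y)-f(x))}(I(y)-I(x))$.

Take the decreasing word of the rectangle $[0,k]\times[-J,J]$. Approximate its lines, as $\beta\to\infty$, by smooth lines of the same drifts in the norm $\sup_x|f(x)|/(1+|x|)$. Fill in the rectangle by $\beta$-swaps. All the resulting lines converge in this norm to those of the array. Indeed, suppose the two inputs converge and their drifts differ by $d>0$. For each $\ep\in(0,d)$ and all large $\beta$, their difference is within $\ep|z|+C_\ep$ of $dz$. The same then holds for $\beta^{-1}\log I$, and Laplace's method gives locally uniform convergence to the running maximum. In Steps 2 and 3 all lines are those at inverse temperature $\beta$.

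\medskip\noindent
\textbf{Step 2: Removing lines.} The operator $\partial_f^*=-e^{-\beta f(x)}\partial_xe^{\beta f(x)}$ removes a bottom line $f$ from the kernel of a stack. The operator $\partial_f=e^{\beta f(y)}\partial_ye^{-\beta f(y)}$ removes a top line $f$. Let $K_i$ be the kernel of the $k$ lines from $(0,i)$ to $(k,i)$, and let $A_i'$ be the line from $(k,i-1)$ to $(k,i)$. The two routes from $(0,i-1)$ to $(k,i)$ along the boundary of this strip have the same kernel. Applying $\partial^*_{A_i}\partial_{A_i'}$ to it gives $\partial^*_{A_i}K_{i-1}=\partial_{A'_i}K_i$. Operators in $x$ commute with operators in $y$, so
\begin{equation}\label{E:symmetric}
\partial^*_{A_i}\cdots\partial^*_{A_1}K_0=\partial_{A_1'}\cdots\partial_{A_i'}K_i.
\end{equation}
Let $U_i(z)$ be this function at $(z,y)$. By the right side of \eqref{E:symmetric}, $U_i$ is annihilated by $\partial^*_{f_k}\cdots\partial^*_{f_1}$, where $f_1,\dots,f_k$ are the lines of $K_i$. Hence $|U_i(z)|\le e^{-\beta bz+o(z)}$ as $z\to\infty$. By Rolle's theorem, $U_i$ has at most $k-1$ zeros, counted with multiplicity, unless it vanishes identically.

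\medskip\noindent
\textbf{Step 3: Counting zeros.} We claim that $U_i$ has exactly $k-1$ zeros and is positive to the left of the smallest one, $\ga_i^\beta$. This holds for $U_0$, which has a zero of multiplicity $k-1$ at $y$. Assume it for $U_i$. Since $a<b$, the function $e^{\beta A_{i+1}}U_i$ tends to zero at $+\infty$. So its derivative has $k-1$ zeros in $[\ga_i^\beta,\infty)$, and these are all the zeros of $U_{i+1}$. Thus $\ga_{i+1}^\beta\ge\ga_i^\beta$. Also
\begin{equation}\label{E:dirichlet}
U_i(z)=\int_z^{\ga_i^\beta}e^{\beta(A_{i+1}(z')-A_{i+1}(z))}\,U_{i+1}(z')\,dz',
\end{equation}
which shows that $U_{i+1}$ is positive to the left of its zeros. This proves the claim.

Let $g_i$ be the bottom line of $K_i$. In the same way, $\partial^*_{g_i}U_i$ has at most $k-2$ zeros, and Rolle's theorem places all of them in $[\ga_i^\beta,\infty)$. Hence $e^{\beta g_i}U_i$ is decreasing on $(-\infty,\ga_i^\beta)$.

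\medskip\noindent
\textbf{Step 4: Zero temperature.} Set $W_i^\beta=\beta^{-1}\log U_i$ on $(-\infty,\ga_i^\beta)$ and $W_i^\beta=-\infty$ elsewhere. Then $W_i^\beta+g_i$ is nonincreasing. By Helly's theorem, along a sequence $\beta\to\infty$ we have $\ga_i^\beta\to\ga_i$, and $W_i^\beta$ converges pointwise in $[-\infty,\infty]$. Let $W_i$ be the left-continuous version of the limit. It is upper semicontinuous, and $W_0(z)=G((z,0,0),Q)$.

If $W_{i+1}$ took the value $+\infty$, it would do so on a left half-line, and then so would $W_i$, by \eqref{E:dirichlet}. Hence $W_i<\infty$ for all $i$. Now apply Laplace's method to \eqref{E:dirichlet}. The exponent is $\beta$ times the sum of a nonincreasing function and $A_{i+1}-g_{i+1}$. The latter converges in our norm and has drift $a-b<0$, which controls the tail of the integral. This gives \eqref{E:barrier} at every $z<\ga_i$ where $W_i$ and $W_{i+1}$ are continuous. Left limits give it for all $z\le\ga_i$.

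Steps 2--4 apply equally to the rotated rectangle, and give $(\ga^*,W^*)$ along a further subsequence. By \eqref{E:symmetric} with $i=j$, the analogue of $U_j$ for that rectangle, evaluated at $-y$, equals $U_j(x)$. If both points are outside their barriers, then $\lim\beta^{-1}\log U_j(x)$ lies in both intervals.
\end{proof}

Next we locate a barrier by means of stationary profiles. Fix a barrier for $Q$ of height $J$. By \eqref{E:evolution} and \eqref{E:barrier}, for $\la>b$,
\begin{equation}\label{E:Gamma}
h^\la(Q)=\max\big\{h^\la(\pi_0,0,0)+|\pi|+W_J(\pi_J):\ \pi\text{ admissible from level $0$ to level $J$}\big\}.
\end{equation}
Let $\Gamma^\la$ be a maximizer. Geodesics in the next lemma start at level $0$, and paths are compared coordinatewise.

\begin{lemma}\label{L:cross}
Let $P$ be on level $J$, let $D(\la)=h^\la(Q)-h^\la(P)$, and let $b<\la<\mu$.
\begin{enumerate}[label=(\roman*),nosep]
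\item If $D(\la)<D(\mu)$, then every $\la$-geodesic $\pi$ to $P$ satisfies $\pi<\Gamma^\mu$, and so is admissible.
\item If $D(\la)>D(\mu)$, then every admissible $\mu$-geodesic $\pi$ to $P$ satisfies $\Gamma^\la<\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), write $\Gamma=\Gamma^\mu$ and suppose that $i$ is the first index with $\pi_i\ge\Gamma_i$. If $i\ge1$, then
$$
(\pi_0,\dots,\pi_{i-1},\Gamma_i,\dots,\Gamma_J)\qquad\text{and}\qquad(\Gamma_0,\dots,\Gamma_{i-1},\pi_i,\dots,\pi_J)
$$
are paths, and the first is admissible. Use them as candidates for $h^\la(Q)$ and $h^\mu(P)$. If $i=0$, use $\Gamma$ and $\pi$ as these candidates, together with the monotonicity of $h^\mu-h^\la$. In both cases $h^\la(Q)+h^\mu(P)\ge h^\mu(Q)+h^\la(P)$, a contradiction. For (ii), exchange tails at the first index with $\Gamma^\la_i\ge\pi_i$. Both new paths are admissible because both old ones are, and we get $D(\mu)\ge D(\la)$.
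\end{proof}

\begin{corollary}\label{C:shape}
Let $Q-P=(x,k,-J)$ with $k\ge2$ and $J\ge1$, and let $b<\la_1<\la_2<\la_3<\la_4$. If $D(\la_1)<D(\la_2)$ and $D(\la_3)<D(\la_4)$, then $D(\la_2)\le D(\la_3)$.
\end{corollary}

\begin{proof}
After a translation, Proposition \ref{P:barrier} provides a barrier. By Lemma \ref{L:cross}(i), $\Gamma^{\la_2}$ ends strictly to the right of $P$, and every $\la_3$-geodesic to $P$ is admissible. If $D(\la_2)>D(\la_3)$, then $\Gamma^{\la_2}$ ends to the left of $P$ by Lemma \ref{L:cross}(ii).
\end{proof}

\section{Comparing stationary profiles}\label{S:profiles}

From here through Proposition \ref{P:step} we take $b=-1$ and $a=-\kappa$, where $\kappa\in[3/2,3]$. Constants do not depend on $\kappa$. For a point or displacement $u=(x,k,j)$, define its \textbf{position} and \textbf{time} by
$$
\xi(u)=x-k-j/\kappa^2,\qquad T(u)=k+j/\kappa^3.
$$
For $|\la|\le1/2$ we have
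\begin{equation}\label{E:taylor}
m_u'(\la)=\xi(u)+2T(u)\la+O\big((|k|+|j|)\la^2\big).
\end{equation}
Write $D_u(\la)=\nabla_uh^\la(P)$. Its law does not depend on the base point $P$.

\begin{prop}\label{P:profile}
There is a constant $C$ such that the following holds. Let $n\ge2$, $r\ge C\log^2n$ and $rn^{-1/4}\le\de\le1/2$. Let $u=(x,k,-J)$, where $2\le k\le n$, $J\ge1$, $|T(u)|\le n\de$ and $|\xi(u)|\le n\de^2$. Then for every $|\la|\le\de$,
$$
\p\big(|D_u(\la)-m_u(\la)|>r^{3/2}\sqrt n\,\de\big)\le e^{-r/2}.
$$
\end{prop}

The proof is by induction on $\de$. The bound at scale $2\de$ shows that, after a shift of $u$, the function $D_u$ is monotone. Monotonicity then allows us to compare $D_u$ with its averages over longer and longer stretches of the lattice.

\begin{proof}
Fix $u,n,r$, and let $p(\de)$ be the supremum of the probability above over $|\la|\le\de$. Note that $|x|+J\le Cn$. By Lemma \ref{L:mixed}, $D_u(\la)$ is a signed sum of three normal or gamma variables of variance $O(n)$. So \eqref{E:crude} gives $p(\de)\le6e^{-r}$ if $\de>1/4$. If $\de\le1/4$, then the hypotheses also hold for $2\de$, and we will show that
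\begin{equation}\label{E:recursion}
p(\de)\le Cn\big(p(2\de)+e^{-r}\big).
\end{equation}
At most $\log_2n$ iterations then give $p(\de)\le e^{C\log^2n-r}\le e^{-r/2}$.

\medskip\noindent
\textbf{Step 1: Monotonicity.} Let $s=C_0n\de^2$ and $v=u+s$. By \eqref{E:taylor} we can choose the constant $C_0\ge1$ so that $s/2\le m_v'\le2s$ on $[-2\de,2\de]$. The difference $D_v(\la)-D_u(\la)$ is normal with variance $s$. Since $\sqrt n\,\de^2\ge r^2$, for each $|\la|\le2\de$ we have
$$
|D_v(\la)-m_v(\la)|\le2r^{3/2}\sqrt n\,\de+4r\sqrt s<s\de/8
$$
outside an event of probability $p(2\de)+2e^{-r}$. Let $-3\de/2\le\la<\mu\le3\de/2$. If this bound holds at $-2\de,\la,\mu$ and $2\de$, then $D_v(-2\de)<D_v(\la)$ and $D_v(\mu)<D_v(2\de)$. Corollary \ref{C:shape} gives
\begin{equation}\label{E:mono}
\p\big(D_v(\la)>D_v(\mu)\big)\le4p(2\de)+8e^{-r}.
\end{equation}

\noindent
\textbf{Step 2: Doubling.} For $M\ge1$ define
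$$
Y_M(\la)=\frac1M\big(\nabla_v\tau(P)-\nabla_v\tau(P-Me_\la)\big),
$$
so that $Y_1=D_v$. Let $\la<\mu$ be as in Step 1, put $\theta=\mu-\la$, and set
$$
\psi(i,j)=\nabla_v\tau(P)-\nabla_v\tau(P-ie_\la-je_\mu).
$$
The difference $\psi(i,j+1)-\psi(i+1,j)$ is $D_v(\mu)-D_v(\la)$ at the base point $P-ie_\la-je_\mu$. Suppose that it is nonnegative at the $3M$ pairs $i,j\ge0$ with $i+j\in\{M-1,2M-1\}$. Then
$$
\psi(M,0)\le\psi(0,M),\qquad\psi(2M,0)\le\psi(M,M)\le\psi(0,2M).
$$
By Lemma \ref{L:mixed}, $\psi(M,M)-\psi(M,0)-\psi(0,M)$ is a difference of two gamma variables, each of shape $M^2$ and rate $\theta$. Outside an event of probability $4e^{-r}$, its absolute value is at most $8rM/\theta$. Combining these inequalities gives
\begin{equation}\label{E:double}
Y_M(\la)\le Y_{2M}(\mu)+4r/\theta,\qquad Y_M(\mu)\ge Y_{2M}(\la)-4r/\theta.
\end{equation}
By \eqref{E:mono}, the probability that \eqref{E:double} fails is at most $CM(p(2\de)+e^{-r})$.

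\medskip\noindent
\textbf{Step 3: Summing over scales.} Take $\theta=s^{-1/2}$ and $L=\lceil\log_2n\rceil$. Then $L\theta\le L\de/r^2\le\de/2$. Given $|\la|\le\de$, apply \eqref{E:double} with $M=1,2,\dots,2^{L-1}$, moving the slope by $\theta$ each time. We get
$$
Y_{2^L}(\la-L\theta)-4rL\sqrt s\ \le\ D_v(\la)\ \le\ Y_{2^L}(\la+L\theta)+4rL\sqrt s.
$$
Since $2^L\ge n$, Lemma \ref{L:mixed} and \eqref{E:crude} show that each of $Y_{2^L}(\la\pm L\theta)$ is within $Cr$ of its mean $m_v(\la\pm L\theta)$, outside an event of probability $6e^{-r}$. These means are within $2L\sqrt s$ of $m_v(\la)$. Returning from $v$ to $u$ costs $4r\sqrt s$. Hence
$$
|D_u(\la)-m_u(\la)|\le CrL\sqrt s\le r^{3/2}\sqrt n\,\de
$$
outside an event of probability $Cn(p(2\de)+e^{-r})$. This is \eqref{E:recursion}.
\end{proof}

\section{Constructing the coupling}\label{S:coupling}

When $\xi(O)=\xi(Q)$, write $\bar G(O,Q)=G(O,Q)-m_{Q-O}(0)$. Given $n$ and $r$ with $\de=rn^{-1/4}\le1/2$, let $u_n$ be the displacement $(x,n,-J)$ with
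$$
J=\lceil\kappa^3n(1-\de)\rceil,\qquad\xi(u_n)=0.
$$
It exchanges $J$ lines of one drift for $n$ lines of the other, and advances time by $T(u_n)\in[n\de/2,n\de]$.

\begin{prop}\label{P:source}
Let $n\ge2$, $r\ge C\log^2n$ and $\de=rn^{-1/4}\le1/2$. Let $P=(w,0,J)$ and $Q=P+u_n$. Let $O=(x,0,j)$, where $j\ge0$, $\xi(O)=\xi(P)$ and $T(P)-T(O)\ge100n\de$. Outside an event of probability $Ce^{-r/2}$, the following holds for every barrier for $Q$ of height $J$. The point $O$ is outside the barrier, and the interval $W(O)$ lies within $Cr^3n^{1/4}$ of $\bar G(O,P)+m_{Q-O}(0)$.
\end{prop}

\begin{proof}
Write $t=T(u_n)$, $\ell=T(P)-T(O)$ and $m=m_{u_n}(0)$, and note that $n\de^3=r^3n^{1/4}$. We must compare $W(O)$ with $G(O,P)+m$. Let $\eta=c_0\de$ for a small constant $c_0$. Put
$$
P_\pm=P\pm2t\eta,\qquad D_\pm(\la)=h^\la(Q)-h^\la(P_\pm).
$$
We call the part of level $J$ between $P_-$ and $P_+$ the window.

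\medskip\noindent
\textbf{Step 1: The good event.} Choose $c_0$ small, and then the constant in the bound on $r$ large. By \eqref{E:taylor} and Proposition \ref{P:profile}, outside an event of probability $Ce^{-r/2}$,
\begin{equation}\label{E:parabola}
\big|D_\pm(\la)-m-t(\la^2\mp2\eta\la)\big|\le Cn\eta^3+r^{-1/2}n\de^3\le t\eta^2/4,\qquad\la\in\{-\eta,0,\eta,2\eta\}.
\end{equation}
By \eqref{E:taylor}, $m'_{P_--O}\ge\ell\eta/2$ on $[\eta/2,\eta]$ and $m'_{P_+-O}\le-\ell\eta/2$ on $[-\eta,-\eta/2]$. Apply Lemma \ref{L:exit} with $\theta=\eta/4$, and then \ref{G:order}. Outside an event of probability $2e^{-c\ell\eta^3}\le2e^{-cr^4}$, all $\eta$-geodesics to the window cross level $j$ strictly to the right of $O$, and all $(-\eta)$-geodesics to the window cross it strictly to the left.

Finally, outside an event of probability $Ce^{-r}$, the Brownian motions $h^0$ and $h^{\pm\eta}$ oscillate by at most $C(t\eta^2+r\sqrt{t\eta})\le Cn\de^3$ over the window. By \ref{G:compare}, so does $G(O,\cdot)$. The rest of the proof is deterministic.

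\medskip\noindent
\textbf{Step 2: Locating the barrier.} By \eqref{E:parabola},
$$
D_+(\eta)<D_+(2\eta),\qquad D_+(0)>D_+(\eta),\qquad D_-(-\eta)<D_-(0).
$$
Let $\pi^+$ be an $\eta$-geodesic to $P_+$. By the first inequality and Lemma \ref{L:cross}, it is admissible. Hence $x<\pi_j^+\le\ga_j$, so $O$ is outside the barrier. By the other two inequalities and the same lemma, $\Gamma^0$ ends at a point $Z=(z,0,J)$ of the window. By \ref{G:order} there is a $(-\eta)$-geodesic $\pi^-\le\pi^+$ to $P_+$, and it is also admissible.

\medskip\noindent
\textbf{Step 3: The lower bound.} By \eqref{E:Gamma}, $W_J(z)\ge h^0(Q)-h^0(Z)$. By \eqref{E:lattice}, some last passage path $\sigma$ from $O$ to $Z$ satisfies $\sigma\le\pi^+$, and so is admissible. For small $\ep>0$, the path $\sigma\vee(x+\ep)$ is admissible and still ends at $Z$. Therefore
$$
W_j(x+)\ge G(O,Z)+h^0(Q)-h^0(Z)\ge G(O,P)+m-Cn\de^3.
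$$

\noindent
\textbf{Step 4: The upper bound.} Let $\sigma$ be an admissible path from $O$ with $W_j(x)=|\sigma|+W_J(\sigma_J)$. If $\sigma$ ends to the right of $P_+$, take $(\pi,\la)=(\pi^+,\eta)$. Otherwise take $(\pi,\la)=(\pi^-,-\eta)$. On the levels $j,\dots,J$, one of $\sigma\wedge\pi$ and $\sigma\vee\pi$ goes from $O$ to $P_+$. The other goes from $\pi_j$ to $\sigma_J$. It is admissible, and together with the initial part of $\pi$ it is a candidate in \eqref{E:Gamma}. By \eqref{E:lattice},
$$
W_j(x)\le G(O,P_+)+D_+(\la)\le G(O,P)+m+Cn\de^3.\qedhere
$$
\end{proof}

We can now move a pair of points from one axis to the other.

\begin{prop}\label{P:step}
There is a constant $C$ such that the following holds. Let $N\ge2$ be an integer and let $r\ge C\log^2N$. Let $O,Q$ be points with $j$-coordinate zero and the same position, such that
$$
|T(O)|+|T(Q)|\le N,\qquad T(Q)-T(O)\ge CrN^{3/4}.
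$$
There are deterministic points $O',Q'$ with $k$-coordinate zero and that same position, whose times are within $CrN^{3/4}$ of those of $O,Q$, such that
$$
\p\big(|\bar G(O,Q)-\bar G(O',Q')|>Cr^3N^{1/4}\big)\le Ce^{-r/2}.
$$
\end{prop}

\begin{proof}
Proposition \ref{P:source} provides two moves. Each changes $\bar G$ by at most $Cr^3n^{1/4}$, outside an event of probability $Ce^{-r/2}$. By translation invariance, they apply anywhere in the array.

The first move changes the drift. When $j=0$, we have $W_0(x)=G(O,Q)$. So a pair $(O,Q)$ across $n$ lines of drift $b$ may be replaced by the pair $(O,Q-u_n)$, which crosses only lines of drift $a$.

The second move is a translation. Let $(O,P)$ be a pair with equal positions across lines of drift $a$, with $100rn^{3/4}\le T(P)-T(O)\le n/2$, and let $Q=P+u_n$. Take the two barriers of Proposition \ref{P:barrier}, and apply Proposition \ref{P:source} in the array and in its rotation. It places $W(O)$ near $\bar G(O,P)+m_{Q-O}(0)$, and $W^*(-Q)$ near $\bar G(O+u_n,Q)+m_{Q-O}(0)$. The two intervals intersect. So $(O,P)$ may be replaced by $(O+u_n,P+u_n)$, and conversely.

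Now start from the given pair, and let $k_0=T(O)$. Apply the first move with $n=T(Q)-T(O)$. Both points then have $k$-coordinate $k_0$. Translate the pair by $u_{3N-k_0}$ and then by $-u_{3N}$. These two sizes lie in $[2N,4N]$, so the hypotheses of all three moves hold when $C$ is large. Each move preserves position and changes times by at most $r(4N)^{3/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
\textbf{Step 1: The coupling.} For two points on the axis of drift $c$ that differ by $(x,je_c)$, call $G-cx-2\sqrt{xj}$ their centred value. Consider the array with drifts $0$ and $c=-2^M$. Let $B$ be the lines on the axis of drift $0$. Associate to $(X,t)\in\R^2$ the point $(2X+j/c^2,je_c)$ with $j=\lfloor t|c|^3\rfloor$, and let $\cR_M$ be the centred value between two such points. By Brownian scaling and \eqref{E:DOV} with $n=|c|^3$, $\cR_M$ converges in law to $\cR$, uniformly on compact sets. Our coupling is a subsequential limit of the laws of $(B,\cR_M)$.

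\medskip\noindent
\textbf{Step 2: Short pairs.} Fix $p,q$ and $r$, and let $C_1$ be a large constant. The segment $(\phi_\rho(p);\phi_\rho(q))$ has duration $\rho^3(l-k)$. If $l-k\le C_1rN^{3/4}$, then by \ref{F:tails} both terms of $\cE(p,q)$ are at most $C\rho rN^{1/4}$ in absolute value, outside an event of probability $e^{-r}$. So assume that $l-k>C_1rN^{3/4}$.

\medskip\noindent
\textbf{Step 3: Moving from axis to axis.} Put $\la=1/\rho$. Let $c_0=0$, let $-c_1$ be the power of two in $[\la,2\la)$, and let $c_{i+1}=2c_i$ for $i\ge1$. Set $\rho_i=1/(\la-c_i)$ and $\omega_i=\rho/\rho_i$. Then $\rho_i/\rho_{i+1}\in[3/2,3]$. Add the drifts $c_i>-2^M$ to the array. Give a point $(z,je_{c_i})$ the position $z-j\rho_i^2$ and the time $j\rho_i^3$. The points $p$ and $q$ have times $k\rho^3$ and $l\rho^3$, and the same position $\xi=x-k\rho^2$.

Subtract the drift $\la$ from all lines, and measure values and space in units $\rho_i$ and $\rho_i^2$. The axes $c_i,c_{i+1}$ then form the array of Section \ref{S:profiles}, with $\kappa=\rho_i/\rho_{i+1}$. Time is measured in units $\rho_i^3$, and $\bar G$ on either axis is the centred value. Starting from $(p,q)$, apply Proposition \ref{P:step} for $i=0,1,\dots$, with
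$$
N_i=\lceil2N\omega_i^3\rceil,\qquad r_i=Cr(1+i)^2.
$$
Since $(3/2)^i\le\omega_i\le3^i$, we have $r_i\ge C\log^2N_i$, and the total change in each time is at most
$$
\sum_iC\rho_i^3r_iN_i^{3/4}\le C\rho^3rN^{3/4}\sum_i(1+i)^2\omega_i^{-3/4}\le C\rho^3rN^{3/4}.
$$
For large $C_1$ this is at most $\rho^3(l-k)/4$. By induction, the hypotheses of Proposition \ref{P:step} therefore hold at every step. Outside an event of probability $\sum_iCe^{-r_i/2}\le e^{-r}/2$, the total change in the centred value is at most
$$
\sum_iC\rho_ir_i^3N_i^{1/4}\le C\rho r^3N^{1/4}\sum_i(1+i)^6\omega_i^{-1/4}\le C\rho r^3N^{1/4}.
$$

\noindent
\textbf{Step 4: The limit.} The two times converge as $i\to\infty$, say to $t_0<t_1$. On the axis $c_i=-2^M$, a point of position $\xi$ and time $t$ has $j=t/\rho_i^3$. Its coordinates in Step 1 are
$$
\Big(\frac{\xi+j(\rho_i^2-c_i^{-2})}2,\ \frac j{|c_i|^3}\Big)\ \longrightarrow\ \zeta(t):=\Big(\frac\xi2-\la t,\ t\Big).
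$$
So in our coupling $|\bar B[p\to q]-\cR(\zeta(t_0);\zeta(t_1))|\le C\rho r^3N^{1/4}$, outside an event of probability $e^{-r}/2$. Now $\zeta(k\rho^3)=\phi_\rho(p)$ and $\zeta(l\rho^3)=\phi_\rho(q)$. Applying \ref{F:two} with $d=C\rho^3rN^{3/4}$, $d'=0$ and $m=Cr^{2/3}$ proves \eqref{E:tail}.

\medskip\noindent
\textbf{Step 5: Uniformity.} Consider the pairs with $y-x\ge1$ and $N+|x|+|y|\le n$. Round $x$ down and $y$ up to $n^{-100}\Z$. There are at most $n^C$ rounded pairs, and we apply \eqref{E:tail} to each of them with $r=C\log^2n$. For these pairs $\rho$ lies between $n^{-1/2}$ and $2n^{1/2}$. So the image segments lie in $[-Cn^3,Cn^3]^4$, have duration at least $n^{-2}$, and move by at most $n^{-90}$ under rounding. Use \ref{F:modulus} for $\cR$, and the modulus of continuity of the $2n+1$ relevant lines for $B$. Outside events whose probabilities are summable in $n$, rounding changes $\cE$ by at most $n^{-1}\le\rho$. The Borel--Cantelli lemma gives \eqref{E:uniform} whenever $N+|x|+|y|$ is large enough. The remaining pairs form a compact set on which $\cE/\rho$ is continuous.
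\end{proof}

\section{Optimality of the exponent}\label{S:lower}

In this section all segments and random variables depend on $n$, and limits are as $n\to\infty$. Write $X\sim Y$ if $X-Y-c_n\to0$ in probability for some constants $c_n$. Call $X$ \textbf{bounded} if $X-c_n$ is tight for some $c_n$. Shears preserve times and the law of $\cR$, so we may apply them freely.

We first show that approximate linear relations between landscape values force endpoints to be close.

\begin{lemma}\label{L:resample}
Let $u_1=(0,s;0,1)$ with $s\le-1$. Suppose that each of $u_2,\dots,u_m$ satisfies one of the following.
\begin{enumerate}[label=(\roman*),nosep]
\item It ends at a time at most $0$.
\item It starts at a time at most $-1$ and ends at time $1$, and the distance from its part in $\R\times[0,1]$ to the line $x=0$ tends to infinity.
\end{enumerate}
Then $\sum_ia_i\cL(u_i)\not\sim0$ for all fixed real $a_1,\dots,a_m$ with $a_1\ne0$.
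\end{lemma}

\begin{proof}
Take $a_1=1$, and call the sum $Z$. Let $\tilde Z$ be its value after the increment of $\cL$ over $[0,1]$ is replaced by an independent copy. If $Z\sim0$, then $Z-\tilde Z\to0$ in probability. Segments of type (i) do not contribute to this difference, so discard them.

Suppose that $u_i$ starts at $p_i$, passes through $(z_i,0)$ and ends at $(z_i+v_i,1)$. Set
$$
f_i(z)=\cL(p_i;z_i+z,0)-\cL(p_i;z_i,0)+2v_iz,\qquad g_i(z)=\cL(z_i+z,0;z_i+v_i,1)+v_i^2-2v_iz,
$$
and let $\tilde g_i$ be the resampled version of $g_i$. Then
$$
Z-\tilde Z=\sum_ia_i\big[\max(f_i+g_i)-\max(f_i+\tilde g_i)\big]\ge g_1(0)+Y,
$$
where $Y$ is the same sum without the term $\max(f_1+g_1)$. By \ref{F:basic} and \ref{F:two}, the processes $f_i,g_i,\tilde g_i$ are tight. By \ref{F:argmax}, so are all the maximizers.

We claim that $g_1(0)$ is asymptotically independent of $(g_i)_{i\ge2}$. Let $d_n\to\infty$ be half the least distance in (ii), and consider finitely many values $g_i(z)$ with $i\ge2$. By \ref{F:geod} and shear invariance, their geodesics avoid $\{|x|\le d_n\}$, and the geodesic for $g_1(0)$ stays in $\{|x|<d_n\}$, with probability tending to one. In Brownian last passage percolation, maxima over paths confined to disjoint regions are independent. Passing to the limit in \eqref{E:DOV} and \ref{F:geod} for each fixed $n$ proves the claim.

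The family $(g_i)$ is independent of the family $(f_i,\tilde g_i)$. So along a subsequence, $g_1(0)$ and $Y$ converge in law to independent finite variables. The first has unbounded support on the right. Hence $\p(Z-\tilde Z>1)$ does not tend to zero.
\end{proof}

Let $u=(p;q)$ be a vertical segment. Let $h\to\infty$, with $h$ at most a third of the duration of $u$. For bounded $\alpha,\beta\in\R^2$, define
$$
Y^-(\alpha)=\cL(p+\alpha;p+(0,h))-\cL(p;p+(0,h)),\qquad Y^+(\beta)=\cL(q-(0,h);q+\beta)-\cL(q-(0,h);q).
$$
For large $n$ these two processes are independent. They depend only on times within $h$ of the times of $p$ and $q$, respectively.

\begin{lemma}\label{L:local}
Let $u=(p;q)$ be vertical, and suppose that the durations of $u$ and $v$ tend to infinity. If $\cL(v)-\cL(u)$ is bounded, then $v=(p+\alpha;q+\beta)$ with $\alpha,\beta$ bounded, and
$$
\cL(v)-\cL(u)\sim Y^-(\alpha)+Y^+(\beta).
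$$
\end{lemma}

\begin{proof}
Suppose that the difference of the end times tends to infinity along a subsequence. Choose $d\to\infty$ smaller than this difference and than half of each duration. Rescale so that $d$ is the unit of time. Then $\cL(v)-\cL(u)\sim0$, which contradicts Lemma \ref{L:resample} with the later-ending segment as $u_1$. So the end times differ by $O(1)$. By flip symmetry, so do the start times.

Write $u=(0,s;0,t)$, and let $\hat v=(x,s;y,t)$ lie on the line through $v$. By \ref{F:two}, $\cL(\hat v)-\cL(u)$ is bounded. Suppose that $|x|+|y|\to\infty$ along a subsequence. By flip symmetry we may assume $|y|\ge|x|$. Choose $d\to\infty$ with $d\le(t-s)/4$ and $d^{2/3}=o(|y|)$. During $[t-d,t]$, the segment $\hat v$ stays at distance at least $|y|/2$ from $u$. Rescaling again contradicts Lemma \ref{L:resample}. So $x,y$ are bounded, and hence so are $\alpha,\beta$.

For the last claim, translate so that $q=(0,0)$, and fix $K_0>\sup|\beta|+1$. For a point $o$, let $f_o(z)=\cL(o;z,-K_0)-\cL(o;0,-K_0)$. Put $o_\pm=(\pm h^{3/4},-h)$ and fix $K>0$. The function $f_{o_+}-f_{o_-}$ is nondecreasing, and its increment over $[-K,K]$ has mean $8Kh^{3/4}/(h-K_0)\to0$.

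Let $o$ be $p+\alpha$ or $(0,-h)$. By \ref{F:argmax}, with probability tending to one the geodesics from $o$ to $(\pm K,-K_0)$ pass between $o_-$ and $o_+$. Then, by the monotonicity in \ref{F:basic}, the increments of $f_o$ on $[-K,K]$ lie between those of $f_{o_-}$ and $f_{o_+}$. Hence $f_{p+\alpha}-f_{(0,-h)}\to0$ in probability, uniformly on compact sets. The positions at time $-K_0$ of the geodesics from $o$ to $q$ and to $q+\beta$ are tight, again by \ref{F:argmax}. Therefore
$$
\cL(p+\alpha;q+\beta)-\cL(p+\alpha;q)\sim Y^+(\beta).
$$
By flip symmetry, $\cL(p+\alpha;q)-\cL(p;q)\sim Y^-(\alpha)$. Add the two relations.
\end{proof}

The next lemma shows that two increments which add without interaction must come from opposite ends of a segment.

\begin{lemma}\label{L:ends}
Let $u_{00},u_{10},u_{01},u_{11}$ have durations tending to infinity, with $u_{00}$ vertical. Suppose that
$$
X_1=\cL(u_{10})-\cL(u_{00})\qquad\text{and}\qquad X_2=\cL(u_{01})-\cL(u_{00})
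$$
converge after centring to nondegenerate laws, and that $\sum(-1)^{i+j}\cL(u_{ij})\sim0$. Let $t_2$ be the time of the endpoint of $u_{00}$ that is farther from the corresponding endpoint of $u_{01}$, and let $t_1$ be the time of the other endpoint. Let $h\to\infty$. Then along a subsequence, $X_i\sim X_i'$ for $i=1,2$, where $X_i'$ depends only on $\cL$ at times in $[t_i-h,t_i+h]$.
\end{lemma}

\begin{proof}
Decrease $h$ if necessary. By Lemma \ref{L:local}, $u_{ij}=(p+\alpha_{ij};q+\beta_{ij})$ with bounded displacements and $\alpha_{00}=\beta_{00}=0$. Pass to a subsequence where the displacements converge. By \ref{F:two} we may replace them by their limits. Since $Y^-$ and $Y^+$ are independent, the hypothesis and Lemma \ref{L:local} give
$$
\sum(-1)^{i+j}Y^-(\alpha_{ij})\sim0\qquad\text{and}\qquad\sum(-1)^{i+j}Y^+(\beta_{ij})\sim0.
$$

Suppose that the signed measure $\sum(-1)^{i+j}\de_{\beta_{ij}}$ is nonzero. The second sum is then a nontrivial combination of landscape values with a common start point and distinct fixed end points. After centring, it is $o(\ep_n)$ in probability for some $\ep_n\to0$. Choose as $u_1$ a segment with the latest end time, shear it to be vertical, and make $\ep_n^3$ the unit of time. This contradicts Lemma \ref{L:resample}.

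So the signed measure vanishes, and one of $\beta_{10},\beta_{01}$ is zero. In the same way one of $\alpha_{10},\alpha_{01}$ is zero. By nondegeneracy, neither $(\alpha_{10},\beta_{10})$ nor $(\alpha_{01},\beta_{01})$ is zero. Hence $u_{10}$ and $u_{01}$ each move exactly one endpoint in the limit, and they move different ones. Lemma \ref{L:local} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lower}]
Write $b(x,y)=B[(x,0)\to(y,n)]$. If the theorem fails, then along a sequence $n\to\infty$ there are couplings, functions $\Phi,\mu$ and numbers $\ep_n\to0$ with
$$
\sup_{x,y}\ \p\big(|b(x,y)-\cL(\Phi(x,y))-\mu(x,y)|\ge\ep_nn^{1/4}\big)\le\ep_n.
$$
We may assume $\ep_n\ge n^{-1/4}$. Put $H=\sqrt{\ep_n}\,n^{1/4}$. After rescaling $\cL$ and $\Phi$, every sequence of points $(x,y)$ satisfies
\begin{equation}\label{E:assume}
\cL(\Phi(x,y))\sim b(x,y)/H.
\end{equation}
From now on $(x,y)/n$ lies in a fixed closed rectangle in the interior of $I\times I'$. By \eqref{E:DOV}, \ref{F:tails} and convergence of types, the duration of $\Phi(x,y)$ is
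\begin{equation}\label{E:duration}
(1+o(1))\,\frac n{H^3}\Big(\frac{y-x}n\Big)^{3/2}.
\end{equation}

\noindent
\textbf{Step 1: Increments of $b$.} Define
$$
X_1(x,y)=\frac{b(x+H^2,y)-b(x,y)}H,\qquad X_2(x,y)=\frac{b(x,y+H^2)-b(x,y)}H.
$$
Apply Lemma \ref{L:exit} and \ref{G:compare} with the slopes $1/\rho\pm n^{-1/4}$ and $\theta=n^{-1/4}/4$. With probability tending to one, $X_2$ lies between two ordered normal variables of variance one whose means differ by $2Hn^{-1/4}\to0$. So $X_2$ converges to a standard normal after centring. By rotation, so does $X_1$.

By Brownian scaling, $\E b(x,y)=c_n\sqrt{y-x}$ with $c_n=O(\sqrt n)$. For $x\le x'$ and $y\le y'$, the quantity $b(x,y)+b(x',y')-b(x,y')-b(x',y)$ is nonnegative by \eqref{E:lattice}. Hence
\begin{equation}\label{E:quad}
\E\big|b(x,y)+b(x',y')-b(x,y')-b(x',y)\big|\le C(x'-x)(y'-y)/n.
\end{equation}
Consequently, after a shear, the segments $u_{ij}=\Phi(x+iH^2,y+jH^2)$ satisfy the hypotheses of Lemma \ref{L:ends}. Let $t_1(x,y)$ and $t_2(x,y)$ be the times defined there, with ties broken arbitrarily. Then $|t_2-t_1|$ is the duration \eqref{E:duration}.

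\medskip\noindent
\textbf{Step 2: Turning about an endpoint.} We claim that $t_2(x,y)-t_2(x',y)=O(1)$, uniformly over $|x-x'|\le\ep_nn/H$. Otherwise there is a sequence of such points along which this difference tends to infinity in absolute value. By \eqref{E:quad}, $X_2(x,y)\sim X_2(x',y)$. Apply Lemma \ref{L:ends} at both points, with $h$ growing slowly. Along a subsequence, the two variables are equivalent under $\sim$ to functions of $\cL$ on disjoint time intervals. These functions are independent, so $X_2(x,y)\sim0$. This contradicts Step 1.

Any two values of $x$ are joined by $O(H/\ep_n)$ steps of the allowed size. Since $H^4=\ep_n^2n$,
$$
t_2(x,y)-t_2(x',y)=O(H/\ep_n)=o(n/H^3)\qquad\text{for all }x,x',y.
$$
In the same way, $t_1(x,y)-t_1(x,y')=o(n/H^3)$ for all $x,y,y'$.

\medskip\noindent
\textbf{Step 3: The contradiction.} Fix $(x_0,y_0)$ in the interior of our rectangle, let $d=y_0-x_0$, and let $\eta>0$ be small and fixed. By Step 2,
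$$
\sum_{i,j\in\{0,1\}}(-1)^{i+j}(t_2-t_1)\big(n(x_0-i\eta),\,n(y_0+j\eta)\big)=o(n/H^3).
$$
By \eqref{E:duration}, some choice of signs then gives
$$
\pm d^{3/2}\pm(d+\eta)^{3/2}\pm(d+\eta)^{3/2}\pm(d+2\eta)^{3/2}=0.
$$
For small $\eta$, exactly two of the signs must be positive. This is impossible, since $d\mapsto d^{3/2}$ is strictly increasing and strictly convex.
\end{proof}

\section{Open questions}\label{S:open}

Theorems \ref{T:main} and \ref{T:lower} determine the exponent, but they leave a logarithmic gap.

\begin{question}
Is $\E|\cE(p,q)|\le C\rho N^{1/4}$? What is the correct power of the logarithm in \eqref{E:uniform}?
\end{question}

The proof of Theorem \ref{T:lower} turns a geodesic through an angle of order one. There is no room for this in a single scaling window, where we expect that other couplings do better.

\begin{question}
Can the two sides of \eqref{E:DOV} be coupled within $n^{-1/3+o(1)}$ on compact subsets of $\R^4_\uparrow$?
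\end{question}

Finally, Theorem \ref{T:lower} allows arbitrary coordinates and centring. By scale invariance it also allows a constant factor in front of $\cL$, but our proof does not cover a factor that varies.

\begin{question}
Does Theorem \ref{T:lower} hold with $\sigma(x,y)\cL(\Phi(x,y))$ in place of $\cL(\Phi(x,y))$, for an arbitrary deterministic function $\sigma$?
\end{question}

\end{document}
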